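# The sharp regularity of blow-up surfaces for finite-energy solutions of the focusing wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the energy-subcritical equation $\partial_t^2u-\Delta u=|u|^{p-1}u$ in any dimension, we prove that a $C^1$ spacelike hypersurface is locally an ODE-type blow-up surface of a finite-energy solution if and only if it is of class $H^{2p/(p-1)}_{\rm loc}$. In the energy-critical case we obtain the same threshold, except at the endpoint. In one dimension this characterizes the blow-up curves of arbitrary finite-energy solutions near non-characteristic points.

## 1. Introduction

We study real solutions of
$$\Box u=f(u):=|u|^{p-1}u,\qquad \Box=\partial_t^2-\Delta,\qquad (t,x)\in\mathbb R\times\mathbb R^N, \tag{1.1}$$
where $N\ge1$, $p>1$, and $p\le\frac{N+2}{N-2}$ if $N\ge 3$. Put
$$\alpha=\frac2{p-1},\quad r_*=\alpha+2=\frac{2p}{p-1},\quad d=\alpha+1-\frac N2,\quad \kappa=(\alpha(\alpha+1))^{\alpha/2},\quad\gamma=(\alpha+1)(\alpha+2).$$
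Thus $d>0$ in the energy-subcritical case and $d=0$ in the critical case.

### 1.1. Previous results

The following constructions of solutions blowing up on a given spacelike graph $t=\varphi(x)$ are known.

* Kichenassamy and Littman [9] treated analytic surfaces. Kichenassamy [8] treated $p=3$ and $\varphi\in H^r$ with $r>\frac N2+7$. Killip and Visan [10] treated sufficiently differentiable curves when $N=1$.
* Cazenave, Martel and Zhao [2] constructed finite-energy solutions blowing up on the graph near a given point, for $N\le4$ and $\varphi\in C^{q_0}$, where $q_0=2\lfloor 2\alpha+2\rfloor+3$.
* Kadar and Li [7] gave a local construction for all $N$ and all $p>1$, for $\varphi\in H^r$ with $r\ge30(\alpha+1)+\frac{N+1}2+5$. Their solutions are classical, and they also prescribe a second asymptotic datum.

In the converse direction, Caffarelli and Friedman [1] proved $C^1$ regularity of the blow-up surface under conditions on the data. For general finite-energy data, Merle and Zaag proved $C^1$ regularity near non-characteristic points when $N=1$ [11, 12], and near non-characteristic points with ODE profile when $p$ is subconformal [13, 14]. Nouaili [15] improved this to $C^{1,\mu}$, for some $\mu>0$, when $N=1$. For large $r$, Kadar and Li [7] showed that small $H^{r+2}\times H^{r+1}$ perturbations of the ODE solution blow up on a surface of class $H^{r-202(\alpha+1)}$.

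We close the gap between these sufficient and necessary conditions.

### 1.2. Results

A *strong solution* on an open interval $I$ is a solution in $C(I;H^1)\cap C^1(I;L^2)$ which, if $N\ge3$, also lies in $L_{\rm loc}^{2(N+1)/(N-2)}(I\times\mathbb R^N)$. An *energy solution* on an open subset of $\mathbb R^{1+N}$ is a function that agrees near each point with a strong solution. Data in $H^1\times L^2$ generate an energy solution on their maximal influence domain [2, §1.2].

**Definition.** Let $O\subset\mathbb R^N$ be open, and let $\varphi\in C^1(O)$ satisfy $|\nabla\varphi|<1$. Let $u$ be an energy solution on the part $\{t<\varphi(x)\}$ of a neighbourhood of the graph. We say that $u$ has *ODE blow-up* on the graph if, whenever $x_k\to x_\infty\in O$ and $h_k\downarrow0$,
$$h_k^\alpha\,u(\varphi(x_k)+h_kt,\;x_k+h_kx)\longrightarrow\frac{\kappa(1-|\ell|^2)^{\alpha/2}}{(\ell\cdot x-t)^{\alpha}},\qquad\ell=\nabla\varphi(x_\infty), \tag{1.2}$$
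in $H^1_{\rm loc}(\{t<-|x|\})$.

**Theorem 1 (existence).** *Let $r=r_*$ if $p$ is subcritical, and let $r>r_*$ if $p$ is critical.*

*(a) If $\varphi\in H^r(\mathbb R^N)$ and $\|\nabla\varphi\|_\infty<1$, there are $\tau>0$ and an energy solution on $\{\varphi(x)-\tau<t<\varphi(x)\}$ with ODE blow-up on the whole graph of $\varphi$.*

*(b) Let $\varphi$ be of class $H^r$ near $0$, with $\varphi(0)=0$ and $|\nabla\varphi(0)|<1$. There are $\varepsilon,\tau_0>0$ and data in $H^1\times L^2$ at $t=0$ such that the upper boundary of the maximal influence domain contains $\{t=\tau_0+\varphi(x),\ |x|<\varepsilon\}$. The solution has ODE blow-up there. For $|x_0|<\varepsilon$, $T=\tau_0+\varphi(x_0)$ and every $c\in(0,1)$,*
$$\liminf_{h\downarrow0}\;h^{2d-1}\int_{T-h}^T\int_{|x-x_0|<c(T-t)}|\partial_tu|^2\,dx\,dt>0. \tag{1.3}$$

In both cases $r>1+N/2$, so $\varphi\in C^1$.

**Theorem 2 (necessity).** *Suppose an energy solution has ODE blow-up on the graph of $\varphi\in C^1(O)$. If $p$ is subcritical, then $\varphi\in H^{r_*}_{\rm loc}(O)$. If $p$ is critical, then $\varphi\in H^r_{\rm loc}(O)$ for all $r<r_*$.*

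**Corollary 3.** *Let $N=1$ and $p>1$. The blow-up curve of any solution with data in $H^1\times L^2$ is of class $H^{2p/(p-1)}$ near each non-characteristic point. Conversely, every spacelike germ of this class occurs, up to a time translation.*

*If $N\ge2$ and $p<1+\frac4{N-1}$, the same holds near the non-characteristic points with ODE profile (the set $\mathcal R_0$ of [13, 14]).*

Theorem 1(b) contains the main theorem of [2]. For $N=p=3$, the earlier sufficient conditions were $C^{11}$ [2], $H^{r}$ with $r>17/2$ [8], and $H^{67}$ [7]. The necessary and sufficient condition is $H^3$. We do not decide the endpoint $r=r_*$ for critical $p$, and we do not treat supercritical $p$.

### 1.3. Method

We flatten the surface by a map that regularizes $\varphi$ at scale $s$ at distance $s$ from the surface, a classical device for Lipschitz domains. In these coordinates we use the expansion of [8, 9], truncated before its resonance. Its error is controlled by the $H^{r_*}$ norm of $\varphi$.

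This error decays too slowly for the energy methods of [2, 7]. We instead invert the linearized operator by duality from a Carleman estimate; related estimates with inverse-square potentials appear in [6]. Theorem 2 comes from the energy identity, whose quadratic part controls $\|\varphi\|_{H^{r_*}}$ frequency by frequency.

Throughout, $\nabla$ is the spatial gradient, $D=-i\nabla$, $\partial$ is the space-time gradient, and $B_R\subset\mathbb R^N$ is the ball of radius $R$ about $0$.

## 2. Facts from the Cauchy theory

For $M\in[1,\infty]$ let $f_M$ be the odd function with $f_M'(u)=p\min(|u|,M)^{p-1}$. Let $F_M$ be its primitive vanishing at $0$, and put $F=F_\infty$. We use two standard facts.

**(C1)** Data in $H^1\times L^2$ generate a unique local strong solution. Energy solutions with the same data on the base of a truncated light cone agree in that cone [2, Appendix B].

**(C2)** For data that are small in $H^1\times L^2$ and supported in $B_5$, the solution of $\Box u=f_M(u)$ exists for $|t|\le3$. Its energy norm is bounded by a multiple of the norm of the data, uniformly in $M$. If $N\ge3$, so is
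$$\|u\|_{L^{2(N+1)/(N-2)}_{t,x}}+\||D|^{-1/2}\partial u\|_{L^a_{t,x}},\qquad a=\tfrac{2(N+1)}{N-1}.$$
If such data converge weakly and $M_n\to\infty$ (or $M_n=\infty$), the solutions converge weakly to the strong solution of (1.1) with the limiting data.

For finite $M$, the bounds in (C2) follow by a continuity argument. It uses the energy inequality if $N\le2$. If $N\ge3$ it uses the Strichartz inequality [5] and the fractional chain rule [3],
$$\||D|^{1/2}f_M(u)\|_{L^{a'}}\lesssim\||u|^{p-1}\|_{L^{(N+1)/2}}\||D|^{1/2}u\|_{L^a}.$$
A weak limit solves (1.1) and obeys the same bounds, so it is a strong solution by the same linear estimates.

Let $g=dt^2-dx^2$, with gradient $\operatorname{grad}$. For a constant vector field $\mathbf T$ put
$$P[v]=(\mathbf Tv)\operatorname{grad}v-\tfrac12g(dv,dv)\mathbf T,\qquad\text{so that}\quad\operatorname{div}P[v]=\Box v\;\mathbf Tv .$$

**Lemma 2.1.** *Let $\mathcal C=(-1,1)\times B_4$.*

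*(i) Every energy solution satisfies $\operatorname{div}(P[u]-F(u)\mathbf T)=0$.*

*(ii) There is $\epsilon_*>0$ with the following property. Suppose $\Box u_n=f_{M_n}(u_n)$ in $\mathcal C$ with finite $M_n\to\infty$, $\|u_n\|_{H^1(\mathcal C)}\le\epsilon_*$, and $u_n\rightharpoonup u$. Then $u$ is an energy solution on $(-1,1)\times B_1$.*

*(iii) If energy solutions converge in space-time $H^1_{\rm loc}$ to a smooth solution, they converge in $L^\infty_tH^1_x$ on compact sets.*

*Proof.* (i) Since $d\ge0$, rescaling by $u\mapsto h^\alpha u(h\,\cdot)$ about a point makes the data on $B_4$ small. Extending them and using (C1), we may assume that $u$ is as in (C2). Let the subscript $\mu$ denote mollification in $x$. Then
$$\operatorname{div}(P[u_\mu]-F(u_\mu)\mathbf T)=(f(u)_\mu-f(u_\mu))\,\mathbf Tu_\mu .$$
If $N\le2$, the first factor tends to $0$ in $L^2$. If $N\ge3$, it tends to $0$ weakly in $L^{a'}_tH^{1/2,a'}_x$, and the second factor converges strongly in the dual space. In both cases the product tends to $0$ in distributions.

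(ii) By Fatou's lemma, for some $t_0$ and along a subsequence, the data of $u_n$ on $\{t_0\}\times B_4$ have norm at most $\epsilon_*$. Extend them by a bounded linear operator to data supported in $B_5$. Since $f_{M_n}$ is Lipschitz, the resulting solutions equal $u_n$ on $(-1,1)\times B_1$. Apply (C2).

(iii) First, the solutions in (C2) with $M=\infty$ depend continuously on the data. Indeed, if the data converge strongly and $t_n\to t$, the states at time $t_n$ converge weakly, and their energies converge by (i). By the Brezis–Lieb lemma the energy of the difference tends to $0$. The energy is coercive on small states of bounded support, so the convergence is strong.

Now rescale about a point so that the smooth limit is small on $\mathcal C$. Every subsequence has a further subsequence whose data converge strongly on $\{t_0\}\times B_4$ for some $t_0$. Extend the data as in (ii), and use (C1) and continuous dependence. ∎

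## 3. Coordinates and approximate solution

In proving Theorems 1(a) and 2 we reverse time, so that **the solution lies above the surface**.

### 3.1. Coordinates

Let $\psi\in H^1\cap C^1(\mathbb R^N)$ have bounded, uniformly continuous gradient. Fix a real even $\eta\in C_c^\infty(B_1)$ with $\eta(0)=1$. For $z=(s,y)$ with $s>0$, define
$$\Psi(s,\cdot)=\eta(sD)\psi,\qquad\Phi(z)=\Lambda z+(\Psi(z),0),$$
where $\Lambda$ is a Lorentz boost. We use two settings.

* **(A)** $\Lambda=I$, $\psi=\varphi$ is as in Theorem 1(a), and $s\le s_0$ with $s_0\le 1$ small. Implicit constants may depend on $\varphi$ but not on $s_0$.
* **(B)** $\Lambda$ is fixed, $\|\nabla\psi\|_\infty\le\epsilon$ with $\epsilon$ small, and $s>0$ is arbitrary. Implicit constants depend only on $N,p,\Lambda$.

For a space-time multi-index $\beta\ne0$, put $\pi_\beta=s^{|\beta|-1}\partial^\beta\Psi$, and give this variable the *weight* $|\beta|-1$. Differentiating $\eta(s\xi)$ gives $\pi_\beta=\pi_\beta[\nabla\psi]$, where
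$$\pi_\beta[\mathbf h]=\sum_{|\beta'|=|\beta|-1}m_{\beta\beta'}(sD)\cdot(s\nabla)^{\beta'}\mathbf h,\qquad m_{\beta\beta'}\in C_c^\infty(B_1).$$
These operators are convolutions with real Schwartz kernels at scale $s$. Hence $|\pi_\beta[\mathbf h]|\lesssim\|\mathbf h\|_\infty$. Moreover, uniformly in $y$ as $s\to0$,
$$\partial\Psi\to(0,\nabla\psi),\qquad\pi_\beta\to0\quad(|\beta|\ge2). \tag{3.1}$$

In both settings $\Phi\circ\Lambda^{-1}$ preserves vertical lines and is increasing on them. So $\Phi$ is a bi-Lipschitz diffeomorphism onto an upper neighbourhood of $\Sigma=\Phi(\{s=0\})$. It is $C^1$ up to $s=0$, and $s$ is comparable to the vertical distance to $\Sigma$.

We use $z$ as coordinates and take $\mathbf T=\Lambda\partial_t$. Write $dV=\mathsf j\,dz$ for the Minkowski volume, $\mathbf n=\operatorname{grad}s$, and $q=g(ds,ds)$. The functions $\mathsf j,q$ and the components of $g,\mathbf T,\mathbf n$ are smooth functions of $\partial\Psi$. The fields $\mathbf T$ and $\mathbf n$ are uniformly timelike and future-directed, so
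$$q\approx1,\qquad ds(P[v])\approx|\partial v|^2 .$$
In setting (B), $g=ds^2-dy^2+O(\epsilon)$, $\mathsf j=1+O(\epsilon)$ and $\mathbf T=\partial_s+O(\epsilon)$. We write
$$\mathsf e[v]=|\partial v|^2+s^{-2}v^2 .$$

Consider smooth functions of finitely many $\pi_\beta$, defined on a fixed convex neighbourhood of the values taken by $\pi$. Let $\mathcal I_j$ be the ideal generated by the monomials of weight at least $j$. The operators $s\partial$ preserve $\mathcal I_j$ and map every smooth function of $\pi$ into $\mathcal I_1$. Elements of $\mathcal I_1$ are $o(1)$ as $s\to0$, and are $O(\epsilon)$ in setting (B).

### 3.2. The approximate solution

Set $J=\lfloor\alpha\rfloor+2$, so that $\alpha+1<J\le\alpha+2$.

**Lemma 3.1.** *There is a positive function $U=s^{-\alpha}\mathsf U(\pi)$, with $\mathsf U-\kappa q^{\alpha/2}\in\mathcal I_1$, such that*
$$E:=f(U)-\Box U=s^{-\alpha-2}\mathsf E(\pi),\qquad\mathsf E\in\mathcal I_J .$$
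*The functions $\mathsf U$ and $\mathsf E$ do not depend on $\psi$.*

*Proof.* Let $\mathcal W_j$ be the space of finite sums of terms $c(\partial\Psi)\prod_i\partial^{\beta_i}\Psi$, with $c$ smooth, $|\beta_i|\ge2$ and $\sum_i(|\beta_i|-1)=j$. Then
$$\partial\mathcal W_j\subset\mathcal W_{j+1},\qquad\mathcal W_j\mathcal W_k\subset\mathcal W_{j+k},\qquad s^j\mathcal W_j\subset\mathcal I_j,\qquad\Box s\in\mathcal W_1 .$$
We seek $U=\sum_{j<J}s^{j-\alpha}a_j$ with $a_j\in\mathcal W_j$ and $a_0=\kappa q^{\alpha/2}$. We have
$$\Box(s^ka)=k(k-1)qs^{k-2}a+ks^{k-1}(2\mathbf na+a\Box s)+s^k\Box a .$$
Also $U^p=s^{-\alpha-2}a_0^p(1+\mathsf x)^p$ with $\mathsf x=\sum_{j\ge1}s^ja_j/a_0\in\mathcal I_1$, which is small in both settings. Expand $(1+\mathsf x)^p$ to order $J-1$. The remainder lies in $\mathcal I_J$.

Now collect the explicit powers of $s$ in $\Box U-U^p$. The coefficient of $s^{j-\alpha-2}$ lies in $\mathcal W_j$, and it vanishes for $j=0$. For $1\le j<J$ it equals
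$$q\big[(j-\alpha)(j-\alpha-1)-\gamma\big]a_j=q\,(j+1)(j-2\alpha-2)\,a_j$$
plus an element of $\mathcal W_j$ determined by $a_0,\dots,a_{j-1}$. Since $j\le\alpha+1$, we can choose $a_j$ to cancel it. The remaining terms have weight at least $J$. ∎

Rescale about points of $\Sigma$ converging to a point where the slope is $\ell$. By (3.1), $s/h_k$ converges in $C^1_{\rm loc}$ to $c\,(t-\ell\cdot x)$ for some $c>0$, and $q\to c^2(1-|\ell|^2)$. Consequently
$$U\text{ satisfies the time-reversed form of (1.2), with convergence in }C^1_{\rm loc}. \tag{3.2}$$

For $0<s\le1$ define $|b|_{s,k}=\|\langle D\rangle^k\langle sD\rangle^{-J-1}b\|_{L^2(\mathbb R^N)}$.

**Lemma 3.2.** *Let $c\in\mathcal I_J$ and $0<s\le1$. In setting (A), $\|c(\pi)\|_{L^2_y}\lesssim s^J|\varphi|_{s,J+1}$. In setting (B), if $\mathbf h\in L^2$ and $\|\mathbf h\|_\infty\le\epsilon$, then*
$$\|c(\pi[\mathbf h])-c'(0)\pi[\mathbf h]\|_{L^2_y}\lesssim\epsilon\,s^J|\mathbf h|_{s,J}.$$

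*Proof.* The function $c$ is a sum of smooth multiples of monomials $\pi_{\beta_1}\cdots\pi_{\beta_l}$ whose factors have weights $j_i\ge1$, with $j=\sum j_i\ge J$. Let $\tilde{\mathbf h}=\vartheta(sD)\mathbf h$, where $\vartheta\in C_c^\infty(B_2)$ equals $1$ on $B_1$. Then $\pi[\mathbf h]=\pi[\tilde{\mathbf h}]$. The Hölder and Gagliardo–Nirenberg inequalities bound the $L^2$ norm of the monomial by a multiple of
$$s^j\prod_i\|\nabla^{j_i}\tilde{\mathbf h}\|_{2j/j_i}\lesssim\|\mathbf h\|_\infty^{l-1}s^j\|\nabla^j\tilde{\mathbf h}\|_2\lesssim\|\mathbf h\|_\infty^{l-1}s^J|\mathbf h|_{s,J}.$$
This proves the first bound. In $c-c'(0)\pi$, each term has either $l\ge2$ or a coefficient vanishing at $\pi=0$. This gives the factor $\epsilon$. ∎

### 3.3. The equation for the remainder

Put $V=f'(U)$ and $L=\Box-V$, so that $s^2V-\gamma q\in\mathcal I_1$. At points where $M\ge2U$, define
$$\mathcal N=f_M(U+w)-f(U)-Vw,\qquad\mathcal G=F_M(U+w)-F(U)-f(U)w-\tfrac12Vw^2 .$$
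Then $\partial_w\mathcal G=\mathcal N$ and $\partial_U\mathcal G=\mathcal N-\frac12f''(U)w^2$. The equation $\Box(U+w)=f_M(U+w)$ reads $Lw=E+\mathcal N$.

Let $\nu=\min(1,p-1)$ and
$$W=s^{-2}\big(|s^\alpha w|^\nu+|s^\alpha w|^{p-1}\big).$$
Using Taylor's formula where $|w|\le U/2$, and estimating each term separately elsewhere, we get, uniformly in $M$,
$$|\mathcal N|\lesssim W|w|,\qquad|\mathcal G|+U|\partial_U\mathcal G|\lesssim Ww^2. \tag{3.3}$$

Suppose $Lw=\lambda E+\theta\mathcal N$, with $\lambda$ constant and $\theta$ smooth. Then
$$\begin{gathered}\mathcal J:=P[w]-\big(\tfrac12Vw^2+\lambda Ew+\theta\mathcal G\big)\mathbf T,\\ \operatorname{div}\mathcal J=-\tfrac12(\mathbf TV)w^2-\lambda(\mathbf TE)w-(\mathbf T\theta)\mathcal G-\theta(\mathbf TU)\,\partial_U\mathcal G.\end{gathered} \tag{3.4}$$
For finite $M$ and $w\in H^1_{\rm loc}$, this is the linear energy identity with an $L^2_{\rm loc}$ source. It also holds if $M=\infty$, $\lambda=\theta=1$, and $u=U+w$ is an energy solution. In that case $\mathcal J-(P[u]-F(u)\mathbf T)$ is affine in $u$ with smooth coefficients, and Lemma 2.1(i) applies.

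## 4. Proof of Theorem 1

We work in setting (A), on $\mathcal M=(0,s_0)\times\mathbb R^N$ with the measure $dV$. Take $\delta=0$ if $d>0$. If $d=0$, fix a small $\delta$ with $0<\delta<\min(r-r_*,\,J-\alpha-1)$. In both cases $d+\delta>0$. Define
$$\|w\|_X^2=\int s^{-3-2\delta}w^2,\qquad\|v\|_Z^2=\int s^{1+2\delta}\mathsf e[v],\qquad\|E\|_Y^2=\int s^{3-2\delta}\mathsf e[E].$$
Let $Z$ be the completion of $C_c^\infty(\mathcal M)$ in the second norm. Then $\|E\|_{Z'}\le\|E\|_Y$.

Apply Lemma 3.2 to $s^{\alpha+2}E$ and $s^{\alpha+3}\partial E$. This gives
$$\|E\|_Y^2\lesssim\int_0^{s_0}s^{2J-2\alpha-3-2\delta}|\varphi|_{s,J+1}^2\,ds .$$
By Plancherel's theorem, the same integral over $(0,1)$ is $\lesssim\|\varphi\|^2_{H^{r_*+\delta}}$. Therefore
$$\|E\|_Y\to0\quad\text{as }s_0\to0. \tag{4.1}$$

### 4.1. Linear theory

**Lemma 4.1.** *If $s_0$ and $\delta$ are small, there is a linear operator $R:Z'\to X$ with $LR=I$ and with norm bounded independently of $s_0$.*

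*Proof.* We claim that
$$\|v\|_Z\lesssim\|s^{3/2+\delta}Lv\|_{L^2},\qquad v\in C_c^\infty(\mathcal M). \tag{4.2}$$
First let $\delta=0$, and multiply $-Lv$ by $s^2\mathbf nv+\frac12sqv$. As $s_0\to0$ we have $s\,\partial g=o(1)$ and $s^2V=\gamma q+o(1)$. Also
$$\int qv\,\mathbf nv=-\tfrac12\int\operatorname{div}(q\mathbf n)v^2=o(1)\|v\|_Z^2 .$$
Integration by parts therefore gives, up to errors $o(1)\|v\|_Z^2$,
$$\begin{aligned}-\int\Box v\;s^2\mathbf nv&=\int\big(2s(\mathbf nv)^2-sq\,g(dv,dv)\big),\\-\tfrac12\int\Box v\;sqv&=\tfrac12\int sq\,g(dv,dv),\\\int Vv\,\big(s^2\mathbf nv+\tfrac12sqv\big)&=\tfrac\gamma2\int q^2s^{-1}v^2.\end{aligned}$$
In an orthonormal frame with $e_0=\mathbf n/\sqrt q$, the sum of the right sides is
$$\int sq\Big(\tfrac32(e_0v)^2+\tfrac12\sum_{i\ge1}(e_iv)^2\Big)+\tfrac\gamma2\int q^2s^{-1}v^2\gtrsim\|v\|_Z^2 .$$
The Cauchy–Schwarz inequality gives (4.2) for $\delta=0$. For small $\delta$, apply this case to $s^\delta v$ and absorb the commutator $[L,s^\delta]v=O(\delta)s^{\delta-1}\mathsf e[v]^{1/2}$.

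For $H\in Z'$, (4.2) shows that $s^{3/2+\delta}Lv\mapsto\langle H,v\rangle$ is a bounded functional on a subspace of $L^2$. Represent it by an element $k$ of the closure of that subspace, and set $RH=s^{3/2+\delta}k$. Since $L$ is symmetric, $LRH=H$. ∎

Write $\mathcal E_w(s)=\int\mathsf e[w](s,y)\,dy$. Let $\mathcal B$ be the Banach space of $w\in C((0,s_0];H^1)\cap C^1((0,s_0];L^2)$ with
$$\|w\|_{\mathcal B}^2=\|w\|_X^2+\sup_s s^{-2\delta}\mathcal E_w(s)<\infty .$$
Let $K_n=[1/n,s_0]\times\overline B_{2n}$.

**Lemma 4.2.** *Suppose $w\in X$ and $Lw=\lambda E+H$ with $H\in L^2(K_n)$. Then $w\in\mathcal B$, $\mathcal E_w(s)\to0$ as $s\to0$, and*
$$\|w\|_{\mathcal B}\le C_n\big(\|w\|_X+|\lambda|\|E\|_Y+\|H\|_{L^2}\big).$$

*Proof.* Let the subscript $\mu$ denote mollification at scale $\mu$ in the Minkowski variables $(t,x)$. Let $\bar w$ be the average of $|w|$ over the ball of radius $\mu$. Fix $h<1/(4n)$ and a large constant $C_0$. On $C_0\mu\le s\le2h$ we have $Lw_\mu=\lambda E_\mu+k_\mu$, where
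$$k_\mu=(Vw)_\mu-Vw_\mu,\qquad|k_\mu|\lesssim\mu s^{-3}\bar w,\qquad|\partial w_\mu|\lesssim\mu^{-1}\bar w .$$
In particular $|k_\mu\mathbf Tw_\mu|\lesssim s^{-3}\bar w^2$. We also have
$$\operatorname{div}\Big(P[w_\mu]-\big(\tfrac12Vw_\mu^2+\lambda E_\mu w_\mu\big)\mathbf T\Big)=-\tfrac12(\mathbf TV)w_\mu^2-\lambda(\mathbf TE)_\mu w_\mu+k_\mu\mathbf Tw_\mu .$$
Test this against the piecewise linear function of $s$ that rises from $0$ to $1$ on $[C_0\mu,2C_0\mu]$ and falls to $0$ on $[h,2h]$. On the first interval, $\mu^{-1}|\partial w_\mu|^2\lesssim s^{-3}\bar w^2$. Letting $\mu\to0$, we obtain
$$h^{-1}\int_{h<s<2h}\mathsf e[w]\lesssim\int_{s<4h}\big(s^{-3}w^2+\lambda^2s^3\mathsf e[E]\big).$$
By the usual energy inequality on $[h,2h]$, the right side also bounds $\mathcal E_w(h)$. It tends to $0$ with $h$, and it is $\lesssim h^{2\delta}(\|w\|_X^2+\lambda^2\|E\|_Y^2)$.

On $s\ge1/(8n)$, the operator $L$ is strictly hyperbolic, and its coefficients have bounded derivatives of all orders. Existence and uniqueness for its Cauchy problem propagate the regularity and the bound up to $s_0$. ∎

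### 4.2. The nonlinear problem

Choose smooth cutoffs $0\le\theta_n\le1$ supported in $K_n$, equal to $1$ on $[2/n,s_0]\times B_n$, and satisfying $|\partial\theta_n|\lesssim1/s$. Define $\mathcal N$ and $\mathcal G$ with $M=M_n:=n+2\sup_{K_n}U$, and put
$$\mathcal T_n(w)=R\big(E+\theta_n\mathcal N(w)\big).$$
The restriction map $\mathcal B\to L^2(K_n)$ is compact, and $\theta_n\mathcal N$ is Lipschitz in $w$. By Lemmas 4.1 and 4.2, $\mathcal T_n:\mathcal B\to\mathcal B$ is continuous and compact.

Let $\epsilon\in(0,1)$ be small. By (4.1), choose $s_0$ so that $\|E\|_Y\le\epsilon^2$. We claim that $w=\lambda\mathcal T_n(w)$ has no solution with $\lambda\in[0,1]$ and $\|w\|_{\mathcal B}=\epsilon$. The constants below are independent of $n,\lambda,\epsilon,s_0$.

Suppose $w$ is such a solution. The Sobolev inequality gives
$$\|v(s)\|_{L^k}\lesssim s^{1-N/2+N/k}\mathcal E_v(s)^{1/2},\qquad2\le k\le p+1 .$$
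Hence, by Hölder's inequality,
$$\int Wv^2\,dy\lesssim\sum_{k\in\{\nu,\,p-1\}}\big(s^d\mathcal E_w^{1/2}\big)^k\mathcal E_v\lesssim\epsilon^\nu s^{\nu(d+\delta)}\mathcal E_v(s). \tag{4.3}$$
Since $d+\delta>0$, (3.3) and (4.3) yield
$$\Big|\int\theta_n\mathcal N v\Big|\lesssim\epsilon^{1+\nu}\int_0^{s_0}s^{\nu(d+\delta)+\delta}\mathcal E_v^{1/2}\,ds\lesssim\epsilon^{1+\nu}\|v\|_Z .$$
Thus $\|w\|_X\lesssim\epsilon^{1+\nu}$ by Lemma 4.1. The fundamental theorem of calculus on $[s/2,s]$ then gives
$$s^{-2}\|w(s)\|_2^2\lesssim s^{2\delta}\|w\|_X\|w\|_{\mathcal B}\lesssim s^{2\delta}\epsilon^{2+\nu},\qquad s^2\|E(s)\|_2^2\lesssim s^{2\delta}\epsilon^4 .$$
The same argument shows that $s\|E(s)\|_2\to0$ as $s\to0$.

Integrate (3.4), with $\theta=\lambda\theta_n$, between the levels $s'$ and $s$. The flux at $s'$ tends to $0$ as $s'\to0$, by Lemma 4.2. Use $|\mathbf TV|\lesssim s^{-3}$, $|\mathbf TU|\lesssim U/s$, (3.3) and (4.3). We find
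$$s^{-2\delta}\|\partial w(s)\|_2^2\lesssim\epsilon^{2+\nu}+\|w\|_X^2+\|E\|_Y\|w\|_X\lesssim\epsilon^{2+\nu}.$$
Altogether $\epsilon^2=\|w\|_{\mathcal B}^2\lesssim\epsilon^{2+\nu}$, which is false for small $\epsilon$. This proves the claim.

By the Leray–Schauder theorem, $\mathcal T_n$ has a fixed point $w_n$ with $\|w_n\|_{\mathcal B}\le\epsilon$. Along a subsequence, $w_n\rightharpoonup w$ in $H^1_{\rm loc}(\mathcal M)$, and $\mathcal E_w(s)\le\epsilon^2s^{2\delta}$ for almost every $s$. Put $u=U+w$.

On each compact subset of $\mathcal M$, the function $u_n=U+w_n$ solves $\Box u_n=f_{M_n}(u_n)$ for large $n$. Rescale by $h$ about a fixed point of $\mathcal M$. The translate of $h\mathcal C$ meets an interval of levels $s$ of length $O(h)$. So the rescaled function $w_n^h$ satisfies
$$\int_{\mathcal C}\big(|\partial w_n^h|^2+|w_n^h|^{p+1}\big)\lesssim h^{2d}\epsilon^2 .$$
The rescaling of $U$ tends to $0$ in $H^1(\mathcal C)$ as $h\to0$. If $\epsilon$ was chosen small in terms of $\epsilon_*$, Lemma 2.1(ii) shows that $u$ is an energy solution.

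Finally, rescale by $h$ about points of $\Sigma$. Compact subsets of the open cone correspond to regions where $s\approx h$. On them, the squared $H^1$ norm of the rescaled $w$ is $O(h^{2(d+\delta)})$, which tends to $0$. Together with (3.2), this proves part (a).

### 4.3. Proof of part (b)

We return to the original direction of time. Let $\ell=\nabla\varphi(0)$. Choose $\varphi_0\in C_c^\infty$ equal to $\ell\cdot x$ near $0$, with $|\nabla\varphi_0|\le|\ell|$; a mollified Lipschitz truncation will do. Let $\zeta\in C_c^\infty$ equal $1$ near $0$. For small $h$, the function
$$\tilde\varphi=\varphi_0+\zeta(x/h)(\varphi-\ell\cdot x)$$
belongs to $H^r$, equals $\varphi$ near $0$, and has $l:=\|\nabla\tilde\varphi\|_\infty<1$. Let $u$ and $\tau$ be given by part (a) for $\tilde\varphi$.

Choose $k>1$ with $kl<1$, and $0<\tau_0<\tau/2$. The set
$$\mathcal D=\{-\tau_0\le t<\tilde\varphi(x),\ |x|<k\tau_0-(t+\tau_0)\}$$
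and its closed base lie in the domain of $u$. It contains the backward cone of each of its points, down to $t=-\tau_0$. Extend the data of $u$ from the base to $H^1\times L^2$. By (C1), the corresponding maximal solution is defined on $\mathcal D$ and equals $u$ there. Translate time by $\tau_0$.

To obtain (1.3), restrict the integral to $T-h<t<T-h/2$, $|x-x_0|<ch/2$, and apply (1.2). If $(T,x_0)$ belonged to the maximal influence domain, then $\partial_tu$ would lie in $C_tL^2_x$ near that point. The expression in (1.3) would then tend to $0$, because $d\ge0$. Hence $(T,x_0)$ lies on the upper boundary. ∎

## 5. A coercivity estimate

We now use setting (B). Integrals are with respect to $dz$ on $\{s>0\}$. Let
$$\mathcal L=\partial_s^2-\Delta-\gamma s^{-2},\qquad\mathsf l=\partial_\rho^2+1-\gamma\rho^{-2}.$$
For $b\in H^1(\mathbb R^N)$, let $E_b=s^{-\alpha-2}\mathsf E'(0)\pi[\nabla b]$ be the linearization of the error at $\psi=0$.

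**Lemma 5.1.** *There is $m\in C_c^\infty(B_1)$ with $m(0)\ne0$ such that*
$$\widehat{E_b}(s,\xi)=|\xi|^{\alpha+3}\,\hat b(\xi)\,\mathsf g(s|\xi|),\qquad\mathsf g(\rho)=-\mathsf l\big(\rho^{-\alpha-1}m(\rho\xi/|\xi|)\big).$$
*The function $\mathsf g$ vanishes for $\rho\ge1$, and $|\mathsf g|+\rho|\mathsf g'|\lesssim\rho^{J-\alpha-2}$, uniformly in $\xi/|\xi|$.*

*Proof.* It suffices to consider Schwartz functions $b$. Let $U_\lambda$ be the approximate solution for $\psi=\lambda b$, and let $e=\Lambda^{-1}(1,0)$, so that $e^0\ge1$. Define $\tilde U_\lambda$ by
$$\tilde U_\lambda\big(z+\lambda(\eta(sD)b)\,e\big)=U_\lambda(z).$$
This is $U_\lambda$ written in flat coordinates. At $\lambda=0$ it is the exact solution $\kappa s^{-\alpha}$. Differentiating $f(\tilde U_\lambda)-\Box\tilde U_\lambda$ at $\lambda=0$ therefore gives $E_b=-\mathcal L\dot U$, where
$$\dot U=s^{-\alpha}\mathsf U'(0)\pi[\nabla b]+\alpha\kappa e^0s^{-\alpha-1}\eta(sD)b=s^{-\alpha-1}m(sD)b,\qquad m(0)=\alpha\kappa e^0 .$$
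This proves the formula. The bound on $\mathsf g$ holds because $\mathsf E'(0)\pi$ involves only variables of weight at least $J$. ∎

For $0<\tau\le1$ we use the weight
$$\omega(s)=\Big(\frac s{s+\tau}\Big)^{2\alpha+3},\qquad0\le s\omega'\le(2\alpha+3)\omega,\qquad s^2|\omega''|\lesssim\omega .$$
Define
$$\begin{aligned}\|b\|_\omega^2&=\int\omega(1/|\xi|)\,|\xi|^{2r_*}|\hat b|^2\,d\xi,\\A(v,b)&=\|b\|_\omega^2+\int\big(\omega s^{-3}v^2+\omega'|\partial v|^2\big),\\\mathcal Q(v,b)&=\int\omega'\big(\tfrac12|\partial v|^2-\tfrac\gamma2s^{-2}v^2-E_bv\big)+\int\omega\big(\gamma s^{-3}v^2-(\partial_sE_b)v\big).\end{aligned}$$
Let $\|\cdot\|_*$ be the norm on distributions dual to the following norm on test functions:
$$\Big(\sum_{|\beta|\le2}\int\omega^{-1}s^{2|\beta|-1}|\partial^\beta\phi|^2\Big)^{1/2}.$$
By the Cauchy–Schwarz inequality and Lemma 5.1, respectively,
$$\|H\|_*^2\le\int\omega sH^2,\qquad\int\omega s^3\mathsf e[E_b]\lesssim\|b\|_\omega^2. \tag{5.1}$$

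**Proposition 5.2.** *There are $c_0,C>0$, independent of $\tau$, such that*
$$c_0A(v,b)\le\mathcal Q(v,b)+C\|\mathcal Lv-E_b\|_*^2$$
*whenever $b\in H^1$, $v$ vanishes for $s\ge1$, and $\int\omega s^{-1}\mathsf e[v]<\infty$.*

*Proof.* **Step 1: reduction to an ODE.** We may assume that the last norm is finite. By the Hahn–Banach theorem,
$$\mathcal Lv-E_b=\sum_{|\beta|\le2}\partial^\beta(s^{|\beta|-2}H_\beta),\qquad\sum_\beta\int\omega s^{-3}H_\beta^2\le\|\mathcal Lv-E_b\|_*^2 .$$
Take the Fourier transform in $y$. For almost every $\xi$, put
$$\mathsf v(\rho)=\hat v(\rho/|\xi|,\xi),\qquad c=|\xi|^{\alpha+1}\hat b(\xi),\qquad\Omega(\rho)=\frac{\omega(\rho/|\xi|)}{\omega(1/|\xi|)} .$$
The weight $\Omega$ satisfies $\Omega(1)=1$ and the same differential inequalities as $\omega$. Let $K=2\sqrt{2\gamma}$, and let $\|\cdot\|$ be the norm of $L^2((0,K),\Omega\rho^{-3}d\rho)$. On $(0,K)$,
$$\mathsf l\mathsf v=c\,\mathsf g+\sum_{i=0}^2\partial_\rho^i(\rho^{i-2}G_i),\qquad|G_i(\rho)|\lesssim\sum_\beta|\hat H_\beta(\rho/|\xi|,\xi)| .$$
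Set
$$\begin{aligned}\mathsf H(\mathsf v)&=\tfrac12|\mathsf v'|^2+\tfrac12(1-\gamma\rho^{-2})|\mathsf v|^2-\operatorname{Re}(c\,\mathsf g\bar{\mathsf v}),\\\mathsf q(\mathsf v)&=\Omega'\mathsf H(\mathsf v)+\Omega\big(\gamma\rho^{-3}|\mathsf v|^2-\operatorname{Re}(c\,\mathsf g'\bar{\mathsf v})\big).\end{aligned}$$
It suffices to prove
$$c_0\Big(|c|^2+\int_0^\infty\big[\Omega\rho^{-3}|\mathsf v|^2+\Omega'(|\mathsf v'|^2+|\mathsf v|^2)\big]\Big)\le\int_0^\infty\mathsf q(\mathsf v)+C\sum_i\|G_i\|^2. \tag{5.2}$$
Multiplying (5.2) by $|\xi|^2\omega(1/|\xi|)$ and integrating in $\xi$ then gives the proposition.

**Step 2: decomposition.** The equation $\mathsf l\mathsf v=0$ has solutions $\mathsf v_+\sim\rho^{\alpha+2}$ and $\mathsf v_-\sim\rho^{-\alpha-1}$ as $\rho\to0$, and these asymptotics may be differentiated. They are $\sqrt\rho$ times Bessel functions of order $\alpha+\frac32$. A Green function is
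$$\Gamma(\rho,\rho')=-(2\alpha+3)^{-1}\,\mathsf v_+(\min(\rho,\rho'))\,\mathsf v_-(\max(\rho,\rho')).$$
Let $\mathsf v_1=\int_0^K\Gamma(\cdot,\rho')\mathsf g(\rho')\,d\rho'$. Since $J<2\alpha+2$, we have $|\mathsf v_1^{(i)}|\lesssim\rho^{J-\alpha-i}$ on $(0,K)$ for $i\le2$. Green's formula and Lemma 5.1 give $\int_0^1\mathsf v_+\mathsf g=-(2\alpha+3)m(0)$. Hence
$$\mathsf v_1=m(0)\,\mathsf v_-\qquad\text{for }\rho\ge1. \tag{5.3}$$

Next put
$$\mathsf v_2=G_2+\sum_{i=0}^2(-1)^i\int_0^K\partial_{\rho'}^i\Gamma(\cdot,\rho')\,\rho'^{\,i-2}G_i(\rho')\,d\rho',$$
where the derivatives are taken off the diagonal. The kernels, with respect to $d\rho'/\rho'$, are bounded by a multiple of
$$\min\{(\rho/\rho')^{\alpha+2},\ (\rho'/\rho)^{\alpha+1}\}.$$
After conjugation by $\Omega^{1/2}/\rho$, they are $\lesssim\min(\rho/\rho',\rho'/\rho)^{1/2}$. Schur's test gives
$$\|\mathsf v_2\|\lesssim\sum_i\|G_i\|. \tag{5.4}$$
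The identity $\mathsf l\mathsf v_2=\sum_i\partial_\rho^i(\rho^{i-2}G_i)$ holds for $G_i\in C_c^\infty(0,K)$, and hence in general by density.

The function $\mathsf v-c\mathsf v_1-\mathsf v_2$ is a homogeneous solution of finite norm. But $\|\mathsf v_-\|=\infty$, because $\Omega\ge\rho^{2\alpha+3}$ for $\rho\le1$. So on $(0,K)$, for some constant $c'$,
$$\mathsf v=\mathsf v_0+\mathsf v_2,\qquad\mathsf v_0=c\,\mathsf v_1+c'\mathsf v_+ .$$
With $a=|c|+|c'|$ we have $|\mathsf v_0^{(i)}|\lesssim a\rho^{J-\alpha-i}$ for $i\le2$. Since $J-\alpha>1$, it follows that $\|\rho^i\mathsf v_0^{(i)}\|\lesssim a$, and that $\mathsf H(\mathsf v_0)\to0$ as $\rho\to0$.

**Step 3: positivity.** Fix a smooth nonincreasing $\vartheta$ that equals $1$ on $(0,K/2]$ and vanishes near $[K,\infty)$. For $\rho\ge K/2$ we have $\mathsf g=0$, $\Omega\ge1$ and $1-\gamma\rho^{-2}\ge\frac12$.

Since $\mathsf l\mathsf v_0=c\,\mathsf g$, we have $\mathsf q(\mathsf v_0)=(\Omega\mathsf H(\mathsf v_0))'$. By (5.3) and the linear independence of $\mathsf v_\pm$,
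$$\int\vartheta\,\mathsf q(\mathsf v_0)=\int(-\vartheta')\,\Omega\,\mathsf H(\mathsf v_0)\ge c_1a^2$$
with a uniform $c_1>0$.

Expand $\mathsf q(\mathsf v_0+\mathsf v_2)$. In the cross term $\operatorname{Re}\int\vartheta\Omega'\mathsf v_0'\bar{\mathsf v}_2'$, integrate by parts. The boundary term vanishes along a sequence $\rho\to0$, because $\rho^{-1}\Omega'\mathsf v_0'\mathsf v_2$ is integrable. All cross terms are then $O(a\|\mathsf v_2\|)$, and so
$$\int\vartheta\,\mathsf q(\mathsf v)\ge\tfrac12c_1a^2+\tfrac12\int\vartheta\,\Omega'|\mathsf v_2'|^2-C\|\mathsf v_2\|^2 .$$
The first two terms on the right, together with $\|\mathsf v_2\|^2$, control $|c|^2$ and the integral on the left of (5.2) with $\vartheta$ inserted. On the support of $1-\vartheta$,
$$\mathsf q(\mathsf v)\ge\tfrac14\Omega'(|\mathsf v'|^2+|\mathsf v|^2)+\gamma\Omega\rho^{-3}|\mathsf v|^2 .$$
Adding the two parts and using (5.4) proves (5.2). ∎

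## 6. Proof of Theorem 2

### 6.1. Reduction and a priori bounds

The statement is local. Reverse time, and translate so that the point under consideration is the origin. Let $\ell=\nabla\varphi(0)$. Choose the boost $\Lambda$ so that $\Lambda(0,y)=(\ell\cdot\Lambda'y,\Lambda'y)$ for an invertible matrix $\Lambda'$. Fix $\zeta\in C_c^\infty(B_7)$ equal to $1$ on $B_6$, and put
$$\psi(y)=\zeta(y)\big(\varphi(\Lambda'y)-\ell\cdot\Lambda'y\big).$$
Then $\Phi(\{0\}\times B_6)$ lies on the graph.

Let $\epsilon$ be small, depending only on $N,p,\ell$. After rescaling $u$ and $\varphi$, we may assume that $\|\psi\|_{C^1}\le\epsilon$ and that $u$ is defined on $\Phi((0,2)\times B_6)$. This set lies above the graph, because the curves $s\mapsto\Phi(s,y)$ are timelike. Put $w=u-U$, so that $Lw=E+\mathcal N$ with $M=\infty$. We must prove the stated regularity for $\psi$ near $0$.

For $z=(s,y)\in(0,1]\times B_4$, let $Q_z$ be the axis-parallel cube in $(t,x)$ centred at $\Phi(z)$ with side $c_2s$, where $c_2$ is a small constant. Let $w_z=s^\alpha w(\Phi(z)+s\,\cdot)$, which is defined on a fixed cube. We claim that
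$$w_z\text{ is bounded in }H^1\cap L^\infty_tH^1_x,\text{ and tends to }0\text{ there uniformly as }s\to0. \tag{6.1}$$
To see this, take a convergent sequence $z_k$ with $s_k\to0$. Rescale by $s_k$ about the point of the graph vertically below $\Phi(z_k)$. The rescaled cubes lie in a fixed compact subset of the open cone, so (1.2), (3.2) and Lemma 2.1(iii) apply. Boundedness for $s$ away from $0$ holds because $u$ is an energy solution.

Covering by cubes $Q_z$ with bounded overlap, we deduce
$$\int_{(0,1)\times B_4}s^{2\alpha+2}\big(\mathsf e[w]+Ww^2+s^2E^2\big)<\infty. \tag{6.2}$$

We run the argument below twice, with $R=3$ and with $R=1$. Let $a_z=\|w_z\|_{L^\infty_tL^{p+1}_x}$ and
$$\sigma(s)=s^{1/2}+\sup\big\{a_z^\nu+a_z^{p-1}:\ z=(s',y),\ s'\le\min(1,2s),\ |y|<R+1\big\}.$$
By (6.1), $\sigma$ is bounded on $(0,2)$, and $\sigma(s)\to0$ as $s\to0$. Apply the Hölder and Sobolev inequalities on the time slices of each cube, and sum over the cubes. For $k=\omega/s$ or $k=s/\omega$, and any $\phi\in H^1_{\rm loc}$, this gives
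$$\int_{(0,1)\times B_{R+1}}kW\phi^2\lesssim\int_{s<2}k\,\sigma\,\mathsf e[\phi]. \tag{6.3}$$

### 6.2. Localization

We absorb errors along a nested family of cutoffs, as in elliptic regularity theory [4]. Choose $\chi_n\in C_c^\infty(B_{R+1})$, $n\ge0$, such that:

* $0\le\chi_n\le1$, and $\chi_0=1$ on $B_R$;
* $\chi_{n+1}=1$ within distance $2^{-n-2}$ of $\operatorname{supp}\chi_n$;
* $|\nabla^j\chi_n|\le C_j2^{jn}$.

Let $\theta(s)$ be a smooth cutoff equal to $1$ for $s\le\frac12$ and to $0$ for $s\ge1$. Put
$$\tilde\chi_n=\theta\chi_n,\qquad v_n=\tilde\chi_nw,\qquad\psi_n=\chi_n\psi,$$
$$A_n=A(v_n,\psi_n),\qquad S_n=A_n+A_{n+1}+A_{n+2},\qquad D_n=\int\omega s^{-1}\sigma\,\mathsf e[v_n].$$
Since $\omega\le(s/\tau)^{2\alpha+3}$, (6.2) and $\psi\in H^1$ imply
$$A_n+\int\omega s^{-1}\mathsf e[v_n]\le C_\tau4^n. \tag{6.4}$$

Below, $C_*$ denotes constants that may depend on $u$ and $\epsilon$, but not on $n$ or $\tau$. The symbol $\Pi_n$ denotes any quantity $C_*2^{kn}\ge1$ in which $k$ depends only on $N$ and $p$.

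Terms in which a derivative falls on a cutoff are handled by
$$\Pi_n\int_{\operatorname{supp}\tilde\chi_n}\omega\big(\mathsf e[w]+Ww^2\big)\lesssim D_{n+1}+\Pi_n. \tag{6.5}$$
To prove this, split the integral at $s=\frac12\Pi_n^{-2}$. Below this level $\Pi_n\le s^{-1/2}\le\sigma/s$ and $w=v_{n+1}$, so we use the definition of $D_{n+1}$ and (6.3). Above it we use (6.2).

**Lemma 6.1.**
$$\int\omega\big(s|\tilde\chi_nE-E_{\psi_n}|^2+s^3|\tilde\chi_n\partial E-\partial E_{\psi_n}|^2\big)\lesssim\epsilon^2S_n+\Pi_n .$$

*Proof.* The region $s\ge\frac12$ contributes $O(1)$, by Lemma 5.1. For $c\in\mathcal I_J$ and $s\le\frac12$, we claim that
$$\|\chi_nc(\pi[\nabla\psi])-c'(0)\pi[\nabla\psi_n]\|_2\lesssim s^J\big(\epsilon|\psi_{n+1}|_{s,J+1}+\epsilon|\psi_{n+2}|_{s,J+1}+\Pi_n\big). \tag{6.6}$$

Let $\mathbf h=\chi_{n+1}\nabla\psi$. The fields $\nabla\psi$, $\nabla\psi_{n+1}$ and $\mathbf h$ agree within distance $2^{-n-2}$ of $\operatorname{supp}\chi_n$. The kernels of $\pi$ are Schwartz, so the images of these fields under $\pi$ differ by at most $\Pi_ns^J$ on $\operatorname{supp}\chi_n$. Up to such an error, the function in (6.6) is
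$$s^J[\chi_n,m_s(D)]\psi_{n+1}+\chi_n\big(c(\pi[\mathbf h])-c'(0)\pi[\mathbf h]\big),$$
where $s^Jm_s(D)b=c'(0)\pi[\nabla b]$.

Put $k_s(\xi)=\langle\xi\rangle^J\langle s\xi\rangle^{-J-1}$. We have $m_s(\xi)=s^{-J-1}m_1(s\xi)$, where $m_1\in C_c^\infty(B_1)$ vanishes to order $J+1$ at $0$. Hence $|\nabla m_s|\lesssim k_s$. Also $k_s(\xi)\lesssim k_s(\xi')\langle\xi-\xi'\rangle^{2J+1}$. Young's inequality on the Fourier side gives
$$\|[\chi_n,m_s(D)]b\|_2+|b\,\nabla\chi_{n+1}|_{s,J}\le\Pi_n|b|_{s,J}\le\epsilon|b|_{s,J+1}+\Pi_n\|b\|_2 .$$
Since $\mathbf h=\nabla\psi_{n+1}-\psi_{n+2}\nabla\chi_{n+1}$ and $\|\mathbf h\|_\infty\le\epsilon$, Lemma 3.2 now yields (6.6).

Apply (6.6) to $s^{\alpha+2}E$ and $s^{\alpha+3}\partial E$, whose linear parts are $s^{\alpha+2}E_b$ and $s^{\alpha+3}\partial E_b$. The lemma then follows from
$$\int_0^1\omega\,s^{2J-2\alpha-3}|b|_{s,J+1}^2\,ds\lesssim\|b\|_\omega^2+\|b\|_2^2 .$$
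This last bound is a consequence of Plancherel's theorem, of $2J-2\alpha-3>-1$, and of $\omega(s)\le\omega(1/|\xi|)\max(1,s|\xi|)^{2\alpha+3}$. ∎

**Lemma 6.2.** $A_n\lesssim\epsilon S_n+C_*(D_n+D_{n+1})+\Pi_n$.

*Proof.* We estimate the two terms on the right in Proposition 5.2. Write $\chi=\tilde\chi_n$, $v=v_n$ and $b=\psi_n$.

*The equation.* We have
$$\mathcal Lv-E_b=(\mathcal L-\mathsf jL)v+(\mathsf j\chi E-E_b)+\mathsf j\chi\mathcal N+\mathsf j[\Box,\chi]w .$$
We bound the squared $*$-norm of each term.

1. The operator $\mathcal L-\mathsf jL$ is symmetric for $dz$, and $|(\mathcal L-\mathsf jL)\phi|\lesssim\epsilon\sum_{|\beta|\le2}s^{|\beta|-2}|\partial^\beta\phi|$. So the first term contributes $O(\epsilon^2A_n)$.
2. By (5.1) and Lemma 6.1, the second term contributes $O(\epsilon^2S_n+\Pi_n)$.
3. By (3.3),
$$\int|\chi\mathcal N\phi|\lesssim\Big(\int\omega s^{-1}Wv^2\Big)^{1/2}\Big(\int_{\operatorname{supp}\chi}\omega^{-1}sW\phi^2\Big)^{1/2}.$$
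By (6.3), the third term contributes at most $C_*D_n$.
4. We have $|[\Box,\chi]w|^2\le\Pi_n\mathsf e[w]$, so (5.1) and (6.5) bound the fourth term.

Hence
$$\|\mathcal Lv-E_b\|_*^2\lesssim\epsilon^2S_n+C_*(D_n+D_{n+1})+\Pi_n .$$

*The energy identity.* Test (3.4), with $\lambda=\theta=1$, against $\omega\chi^2$. This is legitimate: by (6.2), both $\omega s^{-1}|\mathcal J|$ and $\omega|\operatorname{div}\mathcal J|$ are integrable on $\operatorname{supp}\chi$, so a cutoff near $s=0$ can be removed. We get
$$\int\big(\omega'\chi^2\,ds(\mathcal J)+\omega\chi^2\operatorname{div}\mathcal J+2\omega\chi\,d\chi(\mathcal J)\big)\,\mathsf j\,dz=0 .$$
The left side equals $\mathcal Q(v,b)$ up to the following errors.

1. By (3.3) and (6.3), the terms containing $\mathcal G$ or $\partial_U\mathcal G$ in the first two summands are $\lesssim\int\omega s^{-1}Wv^2\lesssim D_n$.
2. The third summand, and the error in replacing $\chi\partial w$ by $\partial v$, are bounded by the left side of (6.5) plus $\epsilon\int\omega s\chi^2E^2$. The latter is $\lesssim\epsilon S_n+\Pi_n$, by (5.1) and Lemma 6.1.
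3. In the terms quadratic in $v$, we replace $g,\mathsf j,\mathbf T,s^2V,s^3\mathbf TV$ by $ds^2-dy^2,\,1,\,\partial_s,\,\gamma,\,-2\gamma$, respectively. This costs $O(\epsilon A_n)$.
4. In the terms linear in $v$, we replace $\mathsf j\chi E\,ds(\mathbf T)$ by $E_b$, and $\mathsf j\chi\mathbf TE$ by $\partial_sE_b$. By (5.1) and Lemma 6.1, this costs $\lesssim A_n^{1/2}(\epsilon^2S_n+\Pi_n)^{1/2}\lesssim\epsilon S_n+\Pi_n$.

Thus $|\mathcal Q(v,b)|\lesssim\epsilon S_n+D_n+D_{n+1}+\Pi_n$. Proposition 5.2 applies by (6.4), and finishes the proof. ∎

### 6.3. Conclusion

Let $k$ be the exponent in the term $\Pi_n$ of Lemma 6.2, and put $\lambda=2^{-k-3}$. Define
$$\mathbf A(\tau)=\sum_n\lambda^nA_n,\qquad\mathbf e(s)=\sum_n\lambda^n\int\mathsf e[v_n](s,y)\,dy,\qquad I(\tau)=\int_0^1\omega\,\mathbf e\,\frac{ds}s .$$
By (6.4), $\mathbf A(\tau)$ and $I(\tau)$ are finite. Multiply the inequality of Lemma 6.2 by $\lambda^n$ and sum. The terms $\epsilon S_n$ contribute $O(\epsilon\lambda^{-2})\mathbf A$. We fix $\epsilon$, depending only on $N,p,\ell$, so that they can be absorbed. The result is
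$$\mathbf A(\tau)\le C_*+C_*\int_0^1\omega\,\sigma\,\mathbf e\,\frac{ds}s. \tag{6.7}$$

Since $\sigma(s)\to0$, (6.7) gives $\mathbf A\le\delta I+C_\delta$ for every $\delta>0$. Since $-\tau\partial_\tau\omega=s\omega'$, we also have
$$-\tau I'(\tau)=\int_0^1\omega'\,\mathbf e\,ds\lesssim\mathbf A(\tau).$$
By Gronwall's inequality,
$$I(\tau)+\mathbf A(\tau)\le C_\delta\,\tau^{-\delta}\qquad\text{for all }\delta>0\text{ and }0<\tau\le1. \tag{6.8}$$
On the other hand,
$$\int_{|\xi|\le1/\tau}|\xi|^{2r_*}|\hat\psi_0|^2\,d\xi\lesssim\mathbf A(\tau). \tag{6.9}$$
Hence $\psi_0\in H^r$ for every $r<r_*$. This proves the critical case.

Now let $d>0$. Use (6.8) with $R=3$ and $\delta=d$. For $|y|<2$ and small $s$, we have $w=v_0$ on $Q_z$, so
$$\|w_z\|_{L^\infty_tL^2_x}^2\lesssim\|w_z\|_{H^1}^2\lesssim s^{2d-1}\int_{Q_z}\mathsf e[w]\lesssim s^{2d}I(s)\le C_*s^d .$$
Interpolate with the $L^\infty_tH^1_x$ bound in (6.1). Since $p+1$ is a subcritical Sobolev exponent, $a_z$ is bounded by a constant times a positive power of $s$.

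Therefore, in the argument with $R=1$, we have $\sigma(s)\le C_*s^{c_3}$ for some $c_3>0$. By (6.8) for $R=1$,
$$\int_\tau^{2\tau}\mathbf e\,\frac{ds}s\lesssim I(\tau)\le C_*\tau^{-c_3/2}.$$
Summing over dyadic $\tau$ shows that the right side of (6.7) is bounded independently of $\tau$. Letting $\tau\to0$ in (6.9) gives $\psi_0\in H^{r_*}$. Since $\psi_0=\psi$ on $B_1$, Theorem 2 follows. ∎

## 7. Proof of Corollary 3

Let $t=T(x)$ be the blow-up surface. Define
$$w_x(y,s)=e^{-\alpha s}u(T(x)-e^{-s},\,x+e^{-s}y),\qquad\mathbf w_x=(w_x,\partial_sw_x),$$
$$\mathbf k_\ell=\big(\kappa(1-|\ell|^2)^{\alpha/2}(1+\ell\cdot y)^{-\alpha},\;0\big),\qquad|\ell|<1 .$$
Let $\mathcal H$ be the space with norm
$$\|(v_1,v_2)\|_{\mathcal H}^2=\int_{B_1}\big(v_1^2+|\nabla v_1|^2-(y\cdot\nabla v_1)^2+v_2^2\big)(1-|y|^2)^{\alpha-(N-1)/2}\,dy .$$
Let $\mathcal R_0$ be the set of non-characteristic points $x$ such that $\mathbf w_x(s)$ converges in $\mathcal H$ to some $\pm\mathbf k_\ell$. In the range of the corollary, Merle and Zaag proved the following.

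* If $N=1$, every non-characteristic point belongs to $\mathcal R_0$ [11].
* The set $\mathcal R_0$ is open, $T\in C^1(\mathcal R_0)$, and the limit at $x$ is $\pm\mathbf k_{\nabla T(x)}$ with a locally constant sign [12, 14].
* There are $\epsilon_0,K_0>0$ with the following property. If $x$ is non-characteristic and $\|\mathbf w_x(\bar s)-\mathbf k_\ell\|_{\mathcal H}\le\epsilon\le\epsilon_0$, then there is $\ell'$ such that $\|\mathbf w_x(s)-\mathbf k_{\ell'}\|_{\mathcal H}\le K_0\epsilon$ for all $s\ge\bar s$ [13, Theorem 1].

Work on a connected component of $\mathcal R_0$. Replacing $u$ by $-u$ if necessary, assume that the sign is $+$. Fix $x_\infty$ in this component, put $\ell=\nabla T(x_\infty)$, and let $0<\epsilon\le\epsilon_0$. Choose a large $\bar s$ with $\|\mathbf w_{x_\infty}(\bar s)-\mathbf k_\ell\|_{\mathcal H}<\epsilon$.

Since $x_\infty$ is non-characteristic, the corresponding closed section of its light cone lies in the open domain of $u$. Hence $x\mapsto\mathbf w_x(\bar s)\in\mathcal H$ is continuous at $x_\infty$, and the same inequality holds for all $x$ near $x_\infty$. By the third fact and the triangle inequality,
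$$\|\mathbf w_x(s)-\mathbf k_\ell\|_{\mathcal H}\le(2K_0+1)\epsilon$$
for these $x$ and all $s\ge\bar s$.

The norm of $\mathcal H$ controls the $H^1\times L^2$ norm on compact subsets of $B_1$. As $\epsilon$ is arbitrary, (1.2) holds with $\varphi=T$. The exponent $p$ is energy-subcritical, so Theorem 2 gives $T\in H^{r_*}_{\rm loc}(\mathcal R_0)$.

The converse is Theorem 1(b). It remains only to note that, for $N\ge2$, the points of the surface constructed there belong to $\mathcal R_0$. They are non-characteristic because the surface is $C^1$ and spacelike. Rescaling about nearby points of the surface extends the convergence (1.2) from the cone to the half-space $\{t<\ell\cdot x\}$. The proof of Lemma 2.1(iii) then gives convergence of the Cauchy data in $H^1\times L^2$ on $\{-1\}\times B_1$, and hence convergence in $\mathcal H$. ∎
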